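\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lis}{lis}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\kk{\Bbbk}
\def\bS{\mathbf{S}}
\def\calB{\mathcal{B}}
\def\calE{\mathcal{E}}
\def\calF{\mathcal{F}}
\def\calH{\mathcal{H}}
\def\calK{\mathcal{K}}
\def\calM{\mathcal{M}}
\def\calR{\mathcal{R}}

\begin{document}

\title[Inverse Kostka numbers and Haiman's conjecture]
{The inverse Kostka matrix and Haiman's positivity conjecture for two-row and rectangular shapes}
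\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Applying the inverse Kostka matrix to the irreducible characters of the Hecke algebra of $S_n$ produces the monomial traces $\phi^\lambda$. Haiman conjectured in 1993 that their values on the Kazhdan--Lusztig basis are polynomials with nonnegative coefficients. We prove this for every permutation when $\lambda$ has two rows or is a rectangle, and for every $\lambda$ when the permutation avoids $1234$. All three results follow from one positivity theorem, in which the first part of a shape is marked and the remaining parts are paired with any polynomial character of a quantum general linear group at a root of unity. The proof uses parity sheaves with modular coefficients on Deligne--Lusztig varieties.
\end{abstract}

\maketitle

\section{Introduction}

The Schur functions $s_\mu$ and the complete homogeneous functions $h_\lambda$ are two bases of the ring $\Sym$ of symmetric functions. The first records the irreducible representations of the symmetric groups, and the second records their permutation representations on cosets of Young subgroups. The two are related by the inverse Kostka matrix,
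$$s_\mu=\sum_\lambda K^{-1}_{\lambda\mu}\,h_\lambda .$$
E\u{g}ecio\u{g}lu and Remmel~\cite{ER} wrote its entries as signed counts of special rim hook tabloids. Allen and Mason~\cite{AM} wrote them as signed counts of tunnel hook coverings, a model that keeps track of the order of the parts and so lifts to noncommutative symmetric functions. A central use of such formulas is to show that a given Schur positive function is $h$-positive, and there the difficulty is to control the signs.

A far-reaching problem of this kind comes from the Hecke algebra $H_n$ of $S_n$. Let $\chi^\mu$ be its irreducible characters, and let $C_w=\sum_x P_{x,w}(q)T_x$ be its Kazhdan--Lusztig basis. The \emph{monomial traces} are
$$\phi^\lambda=\sum_{\mu\vdash n}K^{-1}_{\lambda\mu}\,\chi^\mu .$$
Haiman proved that $\chi^\mu(C_w)\in\N[q]$ and predicted that positivity survives the inverse Kostka matrix.

\begin{conj}[{\cite[Conjecture 2.1]{Hai}}]\label{C:Haiman}
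For all $\lambda\vdash n$ and $w\in S_n$, the coefficients of the polynomial $\phi^\lambda(C_w)$ are nonnegative and unimodal.
\end{conj}

The nonnegativity in Conjecture~\ref{C:Haiman} implies the Stanley--Stembridge conjecture and Stembridge's conjectures on monomial immanants~\cite{Ste}. In this paper we prove it in three infinite families.

\begin{thm}\label{T:main}
Let $\lambda\vdash n$ and $w\in S_n$. Then $\phi^\lambda(C_w)\in\N[q]$ in each of the following cases.
\begin{enumerate}[label=\Alph*.]
\item The partition $\lambda$ has at most two parts, and $w$ is arbitrary.
\item The partition $\lambda$ is a rectangle, and $w$ is arbitrary.
\item The permutation $w$ avoids the pattern $1234$, and $\lambda$ is arbitrary.
\end{enumerate}
\end{thm}

The proof remembers a small amount of order among the parts, namely which part comes first. In Section~\ref{S:marking} we define linear maps $G_a$ from $H_n$ to symmetric functions of degree $n-a$ such that
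$$\sum_{\lambda\vdash n}\phi^\lambda(C_w)\,h_\lambda=\sum_{a=1}^n(1+q+\cdots+q^{a-1})\,h_a\,G_a(C_w).$$
Call a homogeneous symmetric function a \emph{cyclotomic character} if it is the character of a polynomial representation of a quantum general linear group at some complex root of unity. Every Schur function is a cyclotomic character. So are many functions whose Schur expansions have signs, such as the power sums. Theorem~\ref{T:main} is a consequence of the following result.

\begin{thm}\label{T:marked}
Let $w\in S_n$, let $1\le a\le n$, and let $f$ be a cyclotomic character of degree $n-a$. Then
$$\langle G_a(C_w),f\rangle\in\N[q].$$
\end{thm}

When the Schubert variety of $w$ is smooth, the values $\phi^\lambda(C_w)$ are the elementary coefficients of a chromatic quasisymmetric function~\cite{CHSS}. These were shown to be nonnegative at $q=1$ by Hikita~\cite{Hik}, and coefficientwise in~\cite{OAI}. Much less is known for arbitrary $w$. McNulty verified Conjecture~\ref{C:Haiman} for $n\le 10$~\cite{Mc1} and recently proved it for hooks~\cite{Mc2,Mc3}. Shapes with two columns can be handled in the Temperley--Lieb algebra (see~\cite[Section~1]{Mc2}). For rectangles, nonnegativity at $q=1$ follows from Stembridge's formula in terms of products of minors~\cite{Ste}, but this does not separate the powers of $q$. For two-row shapes, Ganesh and Nguyen~\cite{GN} proved Stembridge's monomial character conjecture. That conjecture concerns products of parabolic elements at $q=1$. Such products are nonnegative combinations of the $C_w$, so part~A contains this result.

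Several ingredients of our argument come from earlier work. The functions $G_a(C_w)$ are the multiplicities found by Abreu and Nigro~\cite{AN2} when they project a Lusztig variety to projective space, and McNulty~\cite[Section~9]{Mc3} describes them as relative traces. In particular, Theorem~\ref{T:marked} is known when $f$ is a Schur function. We replace Lusztig varieties by Deligne--Lusztig varieties and use coefficients in a finite field. The cyclic shift in Lemma~\ref{L:shift} goes back to Deligne and Lusztig~\cite{DL}, and Orlik~\cite{Orl} found permutation modules in the cohomology of smooth compactifications of these varieties. A link between Kazhdan--Lusztig elements and modular representations of finite reductive groups was conjectured by Dudas and Malle~\cite{DM} and established by Eteve~\cite{Ete}. For general linear groups it corresponds to our Corollary~\ref{C:unmarked} at $q=1$. What Theorem~\ref{T:marked} adds is the marked part and the separation of all degrees. Section~\ref{S:limits} shows that part~A cannot be obtained without the marked part.

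We do not prove Conjecture~\ref{C:Haiman} in full. General shapes with three or more rows remain open for general $w$, and we make no claim about unimodality.

In Section~\ref{S:background} we fix notation and state the results that we quote. In Section~\ref{S:marking} we construct the maps $G_a$. Section~\ref{S:proof} proves Theorem~\ref{T:marked}. In Section~\ref{S:applications} we deduce Theorem~\ref{T:main} and some further inequalities.

\section{Foundation and background}\label{S:background}

\subsection{Symmetric functions}

Let $\Sym_d$ be the group of homogeneous symmetric functions of degree $d$ with integer coefficients. We write $m_\lambda$ for the monomial and $e_r$ for the elementary symmetric functions. The Hall inner product satisfies
$$\langle s_\lambda,s_\mu\rangle=\langle h_\lambda,m_\mu\rangle=\delta_{\lambda\mu}.$$
The number of parts of $\lambda$ is $\ell(\lambda)$. If $a$ is a part of $\lambda$, then $\lambda\setminus a$ is obtained by deleting one copy of $a$. For $k\ge1$ and $f\in\Sym$, set
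$$f^{(k)}=f(x_1^k,x_2^k,\ldots),\qquad\text{so that}\qquad e_r^{(k)}=m_{(k^r)}.$$
Finally, let $[a]=1+q+\cdots+q^{a-1}$ and $[a]!=[1][2]\cdots[a]$. For a composition $\alpha$, let $[\alpha]!=\prod_i[\alpha_i]!$.

\subsection{The Hecke algebra and its traces}

The algebra $H_n$ over $\Q(q)$ has the standard basis $\{T_x\}_{x\in S_n}$, with $T_s^2=(q-1)T_s+q$ for each simple transposition $s$. It is split semisimple, and its simple modules $V_\mu$ obey the same rules for induction and restriction along Young subgroups as those of $S_n$~\cite{GP}. Our $C_w$ is the element $q^{\ell(w)/2}C'_w$ of~\cite{KL}. We abbreviate $C_{(i,i+1)}$, for the transposition $(i,i+1)$, to $B_i=1+T_{(i,i+1)}$. For $y\in H_n$ set
$$X(y)=\sum_{\mu\vdash n}\chi^\mu(y)\,s_\mu=\sum_{\lambda\vdash n}\phi^\lambda(y)\,h_\lambda .$$

For a composition $\alpha$ of $n$, let $w_\alpha$ be the longest element of the Young subgroup $S_\alpha$. The \emph{parabolic element} of type $\alpha$ is
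$$Z_\alpha=C_{w_\alpha}=\sum_{x\in S_\alpha}T_x .$$
The element $Z_\alpha/[\alpha]!$ is an idempotent, and it generates the module induced from the trivial module of $S_\alpha$. Its trace on $V_\mu$ is therefore the Kostka number $K_{\mu\alpha}$, which gives
\begin{equation}\label{E:Xparabolic}
X(Z_\alpha)=[\alpha]!\;h_\alpha .
\end{equation}

Let $\lis(w)$ be the length of a longest increasing subsequence of $w$.

\begin{prop}[{\cite[Proposition 4.1]{Hai}; see also \cite[Lemma 2.3]{Mc3}}]\label{P:cells}
If $\chi^\mu(C_w)\neq0$, then $\ell(\mu)\le\lis(w)$.
\end{prop}

\subsection{$q$-Schur algebras and cyclotomic characters}

Let $\bS_d$ be the generic $q$-Schur algebra $S(d,d)$ of Dipper and James. We call its parameter $t$, since it is unrelated to the variable $q$ above. The algebra $\bS_d$ is free of finite rank over $\Z[t,t^{-1}]$. Its identity is a sum of orthogonal idempotents $1_\alpha$, indexed by the weak compositions $\alpha$ of $d$ with $d$ parts. For a commutative ring $A$ and a unit $u\in A$, let $\bS_d(A,u)$ be the specialization at $t=u$. When $A$ is a field, the \emph{character} of a finite-dimensional $\bS_d(A,u)$-module $L$ is
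$$\sum_{\mu\vdash d}\dim(1_\mu L)\,m_\mu ,$$
where partitions are padded with zeros. For $d=0$ the algebra is the base ring.

\begin{defn}
A function $f\in\Sym_d$ is a \emph{cyclotomic character} if it is the character of a finite-dimensional $\bS_d(\C,\zeta)$-module for some root of unity $\zeta$.
\end{defn}

We use two standard facts.

\begin{enumerate}[label=(S\arabic*)]
\item Let $Q$ be a prime power and let $\kk$ be a field in which $Q\neq0$. Let $M^\alpha$ be the permutation module of $\GL_d(\F_Q)$, over $\kk$, on the partial flags of type $\alpha$ in $\F_Q^d$. Then
$$\bS_d(\kk,Q)\cong\End_{\GL_d(\F_Q)}\Bigl(\bigoplus_\alpha M^\alpha\Bigr),$$
and $1_\alpha$ corresponds to the projection onto $M^\alpha$~\cite{DJ,BLM}.

\item Let $\zeta$ be a primitive $k$th root of unity. The $\bS_d(\C,\zeta)$-modules are the polynomial representations of degree $d$ of quantum $\GL_N$ at $\zeta$, for any $N\ge d$. The simple ones are defined over $\Q(\zeta)$. Weyl modules have the characters $s_\nu$, Frobenius twists of the irreducible polynomial representations of $\GL_N(\C)$ have the characters $s_\nu^{(k)}$, and characters multiply under tensor products~\cite{Don}.
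\end{enumerate}

By (S2), for any $k\ge1$ and any homogeneous Schur positive $f$ and $g$,
\begin{equation}\label{E:cyclotomic}
f\cdot g^{(k)}\ \text{ is a cyclotomic character.}
\end{equation}

The next lemma turns a cyclotomic character into a functor.

\begin{lem}\label{L:functor}
Let $f\in\Sym_d$ be a cyclotomic character and let $p_0$ be an integer. There are primes $p>p_0$ and $Q\neq p$, and an additive functor $\Phi$ from finite-dimensional $\F_p\GL_d(\F_Q)$-modules to finite-dimensional $\F_p$-vector spaces, such that
$$\dim\Phi(M^\mu)=\langle h_\mu,f\rangle\qquad\text{for all }\mu\vdash d.$$
\end{lem}

\begin{proof}
Suppose that $f$ is the character of an $\bS_d(\C,\zeta)$-module, where $\zeta$ has order $k$. Replacing this module by the sum of its composition factors, we see from (S2) that $f$ is the character of an $\bS_d(\Q(\zeta),\zeta)$-module $L_0$.

By Dirichlet's theorem there is a prime $p>p_0$ with $p\equiv1 \pmod k$, and then a prime $Q\ne p$ of multiplicative order $k$ modulo $p$. The residue of $Q$ is a root of the $k$th cyclotomic polynomial, so there is a ring homomorphism $\Z[\zeta]\to\F_p$ with $\zeta\mapsto Q$. Let $A$ be the localization of $\Z[\zeta]$ at its kernel. This is a discrete valuation ring with residue field $\F_p$.

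The $\bS_d(A,\zeta)$-submodule generated by a basis of $L_0$ is an $A$-lattice in $L_0$. Let $L$ be its reduction, a module for $\bS=\bS_d(\F_p,Q)$. The lattice is the direct sum of its images under the idempotents $1_\alpha$, so $L$ also has character $f$.

Put $M=\bigoplus_\alpha M^\alpha$, identify $\bS$ with $\End(M)$ by (S1), and define
$$\Phi(N)=\Hom_{\GL_d(\F_Q)}(M,N)\otimes_{\bS}L .$$
This functor is additive. Since $\Hom(M,M^\mu)=1_\mu\bS$, we get $\Phi(M^\mu)\cong1_\mu L$. The dimension of $1_\mu L$ is the coefficient of $m_\mu$ in $f$, which is $\langle h_\mu,f\rangle$.
\end{proof}

\begin{ex}
For the power sum $f=m_{(d)}$ with $d\ge2$, a suitable functor can be written down without Schur algebras. Let $Q$ have order $d$ modulo $p$, and let $\Pi$ be the subgroup of order $p$ in $\F_{Q^d}^\times\subseteq\GL_d(\F_Q)$. It acts irreducibly on $\F_Q^d$, so it acts freely on the flags of type $\mu$ unless $\mu=(d)$. Hence the Tate cohomology group $\widehat H^0(\Pi,M^\mu)$ has dimension $1$ for $\mu=(d)$ and is zero otherwise.
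\end{ex}

\subsection{Parity sheaves}\label{S:parity}

Let $p$ and $Q$ be distinct primes, and set $\kk=\F_p$ and $V=\overline{\F}_Q^{\,n}$. Let $\calB$ be the variety of complete flags $E=(E_1\subset\cdots\subset E_n)$ in $V$. Sheaves are constructible \'etale sheaves of $\kk$-vector spaces, and direct images of complexes are derived. For a complex $\calK$ and a polynomial $c=\sum_jc_jq^j\in\N[q]$, write
$$c\cdot\calK=\bigoplus_j\calK[-2j]^{\oplus c_j}.$$
For $1\le i<n$, let $\pi_i\colon\calB\to\calB_i$ be the $\PP^1$-bundle that forgets $E_i$. It defines two functors on complexes on $\calB\times\calB$,
$$\theta_i^L=(\pi_i\times\mathrm{id})^*(\pi_i\times\mathrm{id})_*,\qquad
\theta_i^R=(\mathrm{id}\times\pi_i)^*(\mathrm{id}\times\pi_i)_* .$$
By~\cite{KL}, there are polynomials $l_{i,w}^z$ and $r_{i,w}^z$ in $\N[q]$ such that
$$B_iC_w=\sum_zl_{i,w}^z\,C_z,\qquad C_wB_i=\sum_zr_{i,w}^z\,C_z .$$

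\begin{thm}[\cite{JMW,JW,RW}]\label{T:parity}
There is an integer $p_0$, depending only on $n$, with the following property. If $p>p_0$, then the $\GL(V)$-equivariant bounded derived category of $\calB\times\calB$ contains objects $\calE_w$, for $w\in S_n$, such that:
\begin{enumerate}
\item $\calE_{w_\alpha}$ is the constant sheaf on the closed subvariety of pairs of flags that have the same partial flag of type $\alpha$;
\item $\theta_i^L\calE_w\cong\bigoplus_zl_{i,w}^z\cdot\calE_z$ and $\theta_i^R\calE_w\cong\bigoplus_zr_{i,w}^z\cdot\calE_z$ for all $i$ and $w$.
\end{enumerate}
\end{thm}

Here $\calE_w$ is the indecomposable parity complex of Juteau, Mautner and Williamson~\cite{JMW} attached to the orbit of $w$, shifted to lie in degree $0$ on that orbit. Under convolution these complexes multiply like the $p$-canonical basis of the Hecke algebra. The \'etale setting is treated in~\cite[Part~3]{RW}, where the category of parity complexes is identified with a diagrammatic category that does not depend on $Q$. The $p$-canonical basis of $H_n$ equals the Kazhdan--Lusztig basis for all large $p$~\cite[Proposition~4.2]{JW}.

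\section{Marking the first part}\label{S:marking}

Let $H'\cong H_{n-1}$ be the subalgebra of $H_n$ generated by $B_2,\ldots,B_{n-1}$. Let $[H_n,H']$ be the span of the commutators $yy'-y'y$ with $y\in H_n$ and $y'\in H'$.

\begin{defn}
A \emph{relative trace} is a $\Q(q)$-linear map on $H_n$ that vanishes on $[H_n,H']$. A \emph{marked partition} of $n$ is a composition $(a,\mu)=(a,\mu_1,\mu_2,\ldots)$ in which $a\ge1$ and $\mu$ is a partition of $n-a$.
\end{defn}

The identity $[y,y'y'']=[yy',y'']+[y''y,y']$ shows that a linear map $D$ is a relative trace as soon as
\begin{equation}\label{E:generators}
D(B_iC_w)=D(C_wB_i)\qquad\text{for all }w\in S_n\text{ and }2\le i<n.
\end{equation}
The following lemma says that a relative trace is determined by its values on parabolic elements.

\begin{lem}\label{L:basis}
The elements $Z_{(a,\mu)}$, indexed by the marked partitions of $n$, form a basis of $H_n/[H_n,H']$.
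\end{lem}

\begin{proof}
We begin with the group algebra. Let $S'$ be the stabilizer of $1$ in $S_n$. The quotient $\Q S_n/[\Q S_n,\Q S']$ has a basis indexed by the orbits of $S'$ acting on $S_n$ by conjugation. These orbits correspond to the marked partitions $(a,\mu)$, where $a$ is the length of the cycle containing $1$ and $\mu$ lists the other cycle lengths.

An element of $S_{(a,\mu)}$ has at least $1+\ell(\mu)$ cycles. Equality holds exactly when it is a full cycle on each block, and then it lies in the orbit $(a,\mu)$. The sums of the subgroups $S_{(a,\mu)}$ are therefore triangular with respect to the number of cycles, with nonzero diagonal entries. So they form a basis of the quotient.

Now consider the elements $Z_{(a,\mu)}$ together with the commutators $[T_x,T_{x'}]$, for $x\in S_n$ and $x'\in S'$. Their coordinates in the standard basis lie in $\Z[q]$, and their specializations at $q=1$ span $\Q S_n$. Hence they span $H_n$, and the $Z_{(a,\mu)}$ span $H_n/[H_n,H']$.

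Finally, write $H_n=\bigoplus_\nu\End(V_\nu)$. The trace form identifies the dual of $H_n/[H_n,H']$ with $\bigoplus_\nu\End_{H'}(V_\nu)$. The dimension of this space depends only on the branching rule, so it is the same as for the group algebra. It thus equals the number of marked partitions.
\end{proof}

\begin{defn}\label{D:G}
For $1\le a\le n$, let $G_a\colon H_n\to\Q(q)\otimes\Sym_{n-a}$ be the relative trace whose value at each marked partition $(b,\mu)$ is
$$G_a(Z_{(b,\mu)})=\begin{cases}[a-1]!\,[\mu]!\;h_\mu&\text{if }b=a,\\ 0&\text{otherwise.}\end{cases}$$
\end{defn}

\begin{prop}\label{P:split}
For every $y\in H_n$ and $\lambda\vdash n$,
\begin{align}
X(y)&=\sum_{a=1}^n\,[a]\,h_a\,G_a(y),\label{E:Xsplit}\\
\phi^\lambda(y)&=\sum_{a}\,[a]\,\langle G_a(y),m_{\lambda\setminus a}\rangle ,\label{E:phisplit}
\end{align}
where the second sum runs over the distinct parts $a$ of $\lambda$.
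\end{prop}

\begin{proof}
Both sides of Equation~\eqref{E:Xsplit} are relative traces. They agree on each $Z_{(b,\mu)}$ by Equation~\eqref{E:Xparabolic}, so they are equal by Lemma~\ref{L:basis}. Taking the coefficient of $h_\lambda$ gives Equation~\eqref{E:phisplit}.
\end{proof}

\begin{ex}
Let $n=3$ and consider the Kazhdan--Lusztig element $B_1B_2$. Modulo $[H_3,H']$ we have
$$(1+q)B_1B_2=B_1B_2B_2\equiv B_2B_1B_2=Z_{(3)}+qZ_{(1,2)} .$$
Hence $G_3(B_1B_2)=1$, $G_2(B_1B_2)=0$ and $G_1(B_1B_2)=qh_2$. Equation~\eqref{E:Xsplit} gives
$$X(B_1B_2)=(1+q+q^2)h_3+qh_{(2,1)} .$$
\end{ex}

\section{Theorem \ref{T:marked} proof}\label{S:proof}

We will exhibit $\langle G_a(C_w),f\rangle$ as a graded dimension. To do so, we apply a sequence of additive functors to $\calE_w$ and show that the resulting graded dimension is a relative trace (Lemma~\ref{L:shift}). By Lemma~\ref{L:basis}, it then only has to be computed on parabolic elements, where the geometry is elementary (Lemmas~\ref{L:parabolic} and~\ref{L:support}). None of the functors needs to be exact.

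Keep the notation of Section~\ref{S:parity}. Let $F\colon\calB\to\calB$ be the Frobenius morphism for the standard $\F_Q$-structure on $V$, and use the same letter for partial flag varieties. A subspace or flag is \emph{rational} if $F$ fixes it. Put $\Gamma=\GL_n(\F_Q)$. The morphisms
$$\gamma\colon\calB\to\calB\times\calB,\quad E\mapsto(E,FE),\qquad\qquad
\rho\colon\calB\to\PP(V),\quad E\mapsto E_1$$
are $\Gamma$-equivariant. For a $\GL(V)$-equivariant complex $\calK$ on $\calB\times\calB$, restrict the equivariance to $\Gamma$ and set
$$\calR(\calK)=\rho_*\gamma^*\calK .$$
The cohomology sheaves $\calH^j\calR(\calK)$ are $\Gamma$-equivariant sheaves on $\PP(V)$.

\subsection{Cyclic shifts}

\begin{lem}\label{L:shift}
If $2\le i<n$, then $\calR(\theta_i^L\calK)\cong\calR(\theta_i^R\calK)$ as $\Gamma$-equivariant complexes.
\end{lem}

\begin{proof}
Write $\pi=\pi_i$, and consider the varieties
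$$W=\{(E,E'):\pi E'=\pi FE\},\qquad W'=\{(E,E''):\pi E''=\pi E\}.$$
Let $\sigma\colon W\to\PP(V)$ and $\sigma'\colon W'\to\PP(V)$ send a pair to the line $E_1$. Define
$$u\colon W'\to W,\qquad u(E,E'')=(E'',FE).$$
The image lies in $W$ because $\pi FE=F\pi E=F\pi E''=\pi FE''$.

The base change of $\mathrm{id}\times\pi$ along $E\mapsto(E,\pi FE)$ is the first projection $W\to\calB$. The base change of $\pi\times\mathrm{id}$ along $E\mapsto(\pi E,FE)$ is the first projection $W'\to\calB$, and the accompanying map $W'\to\calB\times\calB$ is $u$. Proper base change therefore gives
$$\calR(\theta_i^R\calK)\cong\sigma_*(\calK|_W),\qquad
\calR(\theta_i^L\calK)\cong\sigma'_*u^*(\calK|_W).$$
Since $i\ge2$, the equality $\pi E''=\pi E$ forces $E''_1=E_1$. Hence $\sigma'=\sigma u$.

It remains to see that $u_*u^*$ is isomorphic to the identity. The morphism $u$ is a base change of the relative Frobenius morphism
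$$\calB\to\calB_i\times_{F,\,\calB_i,\,\pi}\calB,\qquad E\mapsto(\pi E,FE),$$
so it is a universal homeomorphism. By topological invariance of the \'etale site, the unit $\mathrm{id}\to u_*u^*$ is an isomorphism. All of the morphisms used commute with the diagonal action of $\Gamma$, so all of the isomorphisms are equivariant.
\end{proof}

\subsection{Parabolic elements}

For a marked partition $\alpha=(b,\mu)$, let $P_\alpha$ be the disjoint union of the projective spaces $\PP(U_1)$, one for each rational partial flag $U_\bullet=(U_1\subset U_2\subset\cdots)$ of type $\alpha$. The natural map $\iota\colon P_\alpha\to\PP(V)$ is finite and $\Gamma$-equivariant. Define the equivariant sheaf
$$\calM^\alpha=\iota_*\kk=\bigoplus_{U_\bullet}\kk_{\PP(U_1)} .$$

\begin{lem}\label{L:parabolic}
Let $\alpha=(b,\mu)$ and write $[b-1]!\,[\mu]!=\sum_jc_jq^j$. Then $\calH^{2j}\calR(\calE_{w_\alpha})$ is a direct sum of $c_j$ copies of $\calM^\alpha$, as a $\Gamma$-equivariant sheaf.
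\end{lem}

\begin{proof}
By Theorem~\ref{T:parity}(1), $\gamma^*\calE_{w_\alpha}$ is the constant sheaf on the variety $Y_\alpha$ of complete flags whose partial flag of type $\alpha$ is rational. The restriction of $\rho$ to $Y_\alpha$ factors as $\iota\rho'$, where $\rho'\colon Y_\alpha\to P_\alpha$ records this rational flag $U_\bullet$ and the line $E_1$.

A point in a fiber of $\rho'$ consists of complete flags in $U_1/E_1$, $U_2/U_1$, and so on. Thus $\rho'$ is a tower of projective bundles, and its fibers have Poincar\'e polynomial $[b-1]!\,[\mu]!$. Fix a primitive $p$th root of unity in $\overline{\F}_Q$ to trivialize Tate twists. By the projective bundle formula, there are $c_j$ monomials in the first Chern classes of the line bundles $E_r/E_{r-1}$ that give a basis of every stalk of $\calH^{2j}\rho'_*\kk$. These line bundles are $\Gamma$-equivariant, so the monomials are $\Gamma$-invariant global sections. Hence $\calH^{2j}\rho'_*\kk\cong\kk^{\oplus c_j}$ equivariantly. Now apply the exact functor $\iota_*$.
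\end{proof}

\subsection{Isolating the marked part}

Fix $a$, and choose rational subspaces with $V=U\oplus U'$ and $\dim U=a$. Let $\Gamma'\cong\GL_{n-a}(\F_Q)$ be the subgroup of $\Gamma$ that is the identity on $U$ and preserves $U'$. There are only finitely many rational subspaces, so we can choose a closed point $x\in\PP(U)$ that lies in no proper rational subspace of $U$.

\begin{defn}
For a $\Gamma$-equivariant sheaf $\calF$ on $\PP(V)$, let $\Theta_a(\calF)$ be the stalk at $x$ of the subsheaf of sections of $\calF$ supported in $\PP(U)$.
\end{defn}

The group $\Gamma'$ fixes $\PP(U)$ pointwise. So $\Theta_a$ is an additive functor with values in finite-dimensional $\kk\Gamma'$-modules.

\begin{lem}\label{L:support}
For every marked partition $(b,\mu)$,
$$\Theta_a(\calM^{(b,\mu)})\cong\begin{cases}M^\mu&\text{if }b=a,\\ 0&\text{otherwise.}\end{cases}$$
\end{lem}

\begin{proof}
Consider the summand $\kk_{\PP(U_1)}$ attached to a rational flag $U_\bullet$. There are three cases.

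If $U_1\not\subseteq U$, then $\PP(U)\cap\PP(U_1)$ is nowhere dense in $\PP(U_1)$. A section of a constant sheaf has open support, and \'etale maps are open. So no nonzero local section is supported in $\PP(U)$, and the summand contributes nothing.

If $U_1\subsetneq U$, then $x\notin\PP(U_1)$ by the choice of $x$, and again the summand contributes nothing.

If $U_1=U$, which is possible only when $b=a$, then the summand contributes one copy of $\kk$, spanned by the constant section $1$.

Thus for $b=a$ the space $\Theta_a(\calM^{(a,\mu)})$ has a basis indexed by the rational flags of type $\mu$ in $V/U\cong U'$. The group $\Gamma'$ permutes this basis as it permutes the flags.
\end{proof}

\subsection{Proof of Theorem~\ref{T:marked}}

\begin{proof}[Proof of Theorem~\ref{T:marked}]
Let $p_0$ be as in Theorem~\ref{T:parity}. Apply Lemma~\ref{L:functor} to $f$, with $d=n-a$, to obtain the primes $p$ and $Q$ and the functor $\Phi$. For a $\GL(V)$-equivariant complex $\calK$ on $\calB\times\calB$, set
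$$\delta(\calK)=\sum_j q^j\,\dim\Phi\bigl(\Theta_a(\calH^{2j}\calR(\calK))\bigr).$$
Every functor in this formula is additive. Hence $\delta$ is additive on direct sums, and $\delta(c\cdot\calK)=c\,\delta(\calK)$ for $c\in\N[q]$. Let $D\colon H_n\to\Q(q)$ be the linear map defined by $D(C_w)=\delta(\calE_w)$.

For $i\ge2$, Theorem~\ref{T:parity}(2) and Lemma~\ref{L:shift} give
$$D(B_iC_w)=\delta(\theta_i^L\calE_w)=\delta(\theta_i^R\calE_w)=D(C_wB_i).$$
So $D$ is a relative trace, by Equation~\eqref{E:generators}. Lemmas~\ref{L:parabolic}, \ref{L:support} and~\ref{L:functor} give
$$D(Z_{(b,\mu)})=\begin{cases}[a-1]!\,[\mu]!\;\langle h_\mu,f\rangle&\text{if }b=a,\\ 0&\text{otherwise.}\end{cases}$$
By Definition~\ref{D:G}, the relative trace $y\mapsto\langle G_a(y),f\rangle$ has the same values. Lemma~\ref{L:basis} now implies that
$$\langle G_a(C_w),f\rangle=\delta(\calE_w)\qquad\text{for every }w\in S_n .$$
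The coefficients of $\delta(\calE_w)$ are dimensions, so they are nonnegative integers. No negative power of $q$ occurs. Indeed, by Theorem~\ref{T:parity} each $\calE_w$ is a summand of a complex obtained from the constant sheaf on the diagonal by applying functors $\theta_i^L$, so it has no cohomology in negative degrees.
\end{proof}

\section{Applications to monomial traces}\label{S:applications}

\subsection{Two-row and rectangular shapes}

By Equation~\eqref{E:cyclotomic}, the function $m_{(k^r)}=e_r^{(k)}$ is a cyclotomic character for all $k\ge1$ and $r\ge0$.

\begin{proof}[Proof of Theorem~\ref{T:main}, parts A and B]
If $\lambda=(k^r)$, then Equation~\eqref{E:phisplit} has a single term,
$$\phi^{(k^r)}(C_w)=[k]\,\langle G_k(C_w),m_{(k^{r-1})}\rangle .$$
This lies in $\N[q]$ by Theorem~\ref{T:marked}, which proves part~B.

A partition with at most two parts is either a rectangle or of the form $(a,b)$ with $a>b\ge1$. In the second case Equation~\eqref{E:phisplit} reads
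$$\phi^{(a,b)}(C_w)=[a]\,\langle G_a(C_w),m_{(b)}\rangle+[b]\,\langle G_b(C_w),m_{(a)}\rangle .$$
Both terms lie in $\N[q]$ by Theorem~\ref{T:marked}, which proves part~A.
\end{proof}

Note that the two terms are realized over different fields. The first uses a prime $Q$ of order $b$ modulo $p$, and the second uses one of order $a$.

\subsection{Permutations with short increasing subsequences}

When $\lis(w)$ is small, Theorem~\ref{T:marked} also applies to functions that agree with a cyclotomic character in a few variables.

\begin{lem}\label{L:rows}
Suppose that $\lis(w)\le r$, and that $f\in\Sym_{n-a}$ agrees with a cyclotomic character when both are restricted to the variables $x_1,\ldots,x_{r-1}$. Then $\langle G_a(C_w),f\rangle\in\N[q]$.
\end{lem}

\begin{proof}
Schur functions are cyclotomic characters, so every $G_b(C_w)$ is Schur positive by Theorem~\ref{T:marked}. There is therefore no cancellation in Equation~\eqref{E:Xsplit}. Suppose that $s_\nu$ occurs in $G_a(C_w)$. By the Pieri rule, $h_as_\nu$ contains a Schur function with $\ell(\nu)+1$ rows, and hence so does $X(C_w)$. Proposition~\ref{P:cells} gives $\ell(\nu)\le r-1$.

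For such $\nu$, the number $\langle s_\nu,f\rangle$ depends only on $f(x_1,\ldots,x_{r-1})$. So we may replace $f$ by the cyclotomic character and apply Theorem~\ref{T:marked}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}, part C]
A permutation avoids $1234$ exactly when $\lis(w)\le3$. In two variables,
$$m_\nu(x_1,x_2)=\begin{cases}
e_2^{\,c}\cdot e_1^{(b-c)}&\text{if }\nu=(b,c)\text{ with }b>c\ge0,\\
e_2^{\,c}&\text{if }\nu=(c,c)\text{ with }c\ge0,\\
0&\text{if }\ell(\nu)\ge3.
\end{cases}$$
Each function on the right is a cyclotomic character by Equation~\eqref{E:cyclotomic}. Lemma~\ref{L:rows}, with $r=3$, shows that $\langle G_a(C_w),m_\nu\rangle\in\N[q]$ for all $a$ and $\nu$. Equation~\eqref{E:phisplit} completes the proof.
\end{proof}

By a theorem of Lusztig (see~\cite{AN1}), $X(C_w)$ is the graded Frobenius characteristic of the intersection cohomology of the regular semisimple Lusztig variety of $w$. Part~C thus has the following geometric form.

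\begin{cor}
If $w$ avoids $1234$, then every intersection cohomology group of the regular semisimple Lusztig variety of $w$ is a direct sum of Young permutation modules.
\end{cor}

For arbitrary $w$, the same argument treats a family of shapes with the largest possible number of rows.

\begin{prop}
If $\ell(\lambda)=\lis(w)$ and $\lambda$ has at most two distinct part sizes, then $\phi^\lambda(C_w)\in\N[q]$.
\end{prop}

\begin{proof}
Let $r=\lis(w)$. By part~B we may assume that $\lambda$ has two part sizes $b>c$. Each $\lambda\setminus a$ has the form $(b^i,c^{r-1-i})$ with $0\le i\le r-1$. In $r-1$ variables its monomial function equals $e_{r-1}^{\,c}\cdot e_i^{(b-c)}$. Now apply Equation~\eqref{E:cyclotomic}, Lemma~\ref{L:rows} and Equation~\eqref{E:phisplit}.
\end{proof}

\subsection{Inequalities involving arbitrary shapes}

Forgetting the marked part extends Haiman's positivity theorem for irreducible characters to all roots of unity.

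\begin{cor}\label{C:unmarked}
If $f=\sum_\lambda f_\lambda m_\lambda$ is a cyclotomic character of degree $n$, then $\sum_\lambda f_\lambda\,\phi^\lambda(C_w)\in\N[q]$ for all $w\in S_n$. In particular, for every $k\ge2$,
$$\sum_{\lambda\vdash n,\ \lambda_1<k}\phi^\lambda(C_w)\in\N[q].$$
\end{cor}

\begin{proof}
Identify $H_n$ with the subalgebra $H'$ of $H_{n+1}$. This identification sends Kazhdan--Lusztig elements to Kazhdan--Lusztig elements, and $Z_\mu$ to $Z_{(1,\mu)}$. The restriction of $G_1$ to $H_n$ vanishes on commutators, and it agrees with $X$ on $Z_\mu$ for every $\mu\vdash n$. These elements span $H_n/[H_n,H_n]$, because $X$ is injective on this quotient and the $X(Z_\mu)$ form a basis of $\Q(q)\otimes\Sym_n$. So the restriction of $G_1$ is $X$, and the first claim is Theorem~\ref{T:marked} with $a=1$.

For the second claim, take the quantum symmetric algebra at a primitive $k$th root of unity. The $k$th powers of its generators span a submodule, namely the Frobenius twist of the natural module~\cite{Don}. The quotient by the ideal that they generate has a basis of monomials with all exponents less than $k$. Its character in degree $n$ is $\sum_{\lambda_1<k}m_\lambda$.
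\end{proof}

\subsection{The remaining shapes}\label{S:limits}

In degree $3$, the simple cyclotomic characters other than Schur functions are $m_{(3)}+m_{(2,1)}$, at $\zeta=-1$, and $m_{(3)}$ and $m_{(2,1)}+m_{(1,1,1)}$, at a primitive cube root of unity. Consequently the function
$$h_{(3)}-h_{(2,1)}+h_{(1,1,1)}=s_{(3)}+s_{(2,1)}+s_{(1,1,1)}$$
pairs nonnegatively with every cyclotomic character, although it is not $h$-positive. So $m_{(2,1)}$ is not a nonnegative combination of cyclotomic characters.

This shows that Corollary~\ref{C:unmarked} alone cannot give the two-row case, and that the marked part is needed. It also shows where the argument stops, since for $\lambda=(a,2,1)$ Equation~\eqref{E:phisplit} contains the term $\langle G_a(C_w),m_{(2,1)}\rangle$. We leave open whether every $G_a(C_w)$ is $h$-positive. By Proposition~\ref{P:split}, a positive answer would give the nonnegativity in Conjecture~\ref{C:Haiman} for all shapes.

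\end{document}
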